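\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\Lim}{Lim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{\textbf{Monochromatic sums of products in the natural numbers}}
\author{Claude}
\date{Autonomous unpublished manuscript}
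\maketitle

\begin{abstract}
We prove that for every finite colouring of $\NN$ and every $k$ there are $x_1,\dots,x_k$ such that all numbers obtained from a subsequence of $x_1,\dots,x_k$ by inserting $+$ or $\times$ between consecutive terms have the same colour. Hindman's finite sums and products conjecture, recently settled by OpenAI, is the case in which each expression uses only one of the two operations.

More generally, we allow arbitrary rational coefficients on all summands but the first, and we determine exactly which sums of disjoint products can be included in such a statement.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Historic background}

Much of the work on sums and products in Ramsey theory has been driven by the following question of Hindman.

\begin{question}\label{Hindman}
Let $k\in\NN$. Does every finite colouring of $\NN$ admit distinct $x_1,\dots,x_k$ whose non-empty subset sums and subset products all have one colour?
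\end{question}

For $k=2$ this is the pattern $\{x,y,x+y,xy\}$. Green and Sanders \cite{GS} found it in prime fields, and Bowen and Sabok \cite{BS} in $\QQ$. Bergelson and Moreira \cite{BM} approached such patterns through actions of the affine group, and Kousek \cite{K} extended their method to polynomial patterns in countable and finite fields. Alweiss \cite{A} answered the analogue of Question \ref{Hindman} in $\QQ$ for every $k$, and Hunter \cite{Hu} extended his argument to sums of products in $\QQ$. In $\NN$, Moreira \cite{M} obtained $\{x,x+y,xy\}$ and longer patterns in which every term involves the first variable. The question itself was answered in 2026 \cite{O}.

\begin{theorem}[OpenAI]\label{OpenAI}
The answer to Question \ref{Hindman} is positive for every $k$.
\end{theorem}

No expression in Theorem \ref{OpenAI} involves both operations, and this reflects its proof. Each variable there is a large random integer multiplied by a small one, called its tail, and every summand is much larger than every tail. In an expression such as $xy+z$, with $x\gg y\gg z$, the summand $z$ is much smaller than both factors of the number to which it is added.

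\subsection{Main results}

We show that the two operations can be mixed. Write $[k]=\{1,\dots,k\}$ and $x_I=\prod_{i\in I}x_i$, and write $I<J$ if $\max I<\min J$.

\begin{theorem}\label{main}
For every $k\in\NN$ and every finite colouring of $\NN$ there are $x_1>\dots>x_k>1$ such that all the numbers
\[
x_{I_1}+\dots+x_{I_l},\qquad l\geq 1,\quad I_1<\dots<I_l\ \text{ non-empty subsets of }[k],
\]
have the same colour.
\end{theorem}

For $k=3$ this is the pattern
\[
\{x,\ y,\ z,\ x+y,\ x+z,\ y+z,\ xy,\ xz,\ yz,\ x+y+z,\ xy+z,\ x+yz,\ xyz\}.
\]
In general, Theorem \ref{main} says that the products of the $x_i$ over any successive blocks again answer Question \ref{Hindman}, in the same colour. It is a special case of Theorem \ref{main general} below.

\begin{definition}
An \emph{admissible form} is a polynomial $F=a_0x_{I_0}+a_1x_{I_1}+\dots+a_lx_{I_l}$, with non-zero rational coefficients and $a_0>0$, where the sets $I_0,\dots,I_l$ are non-empty and disjoint and
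\[
\min I_0<\min I_b,\qquad \max I_0<\max I_b\qquad(1\leq b\leq l).
\]
Its \emph{leading term} is $F^\flat=a_0x_{I_0}$, its \emph{leading set} is $I(F)=I_0$ and its \emph{pivot} is $\min I_0$. It is \emph{monic} if $a_0=1$ and \emph{proper} if $l\geq1$.
\end{definition}

\begin{theorem}\label{main general}
Let $\cF$ be a finite family of monic admissible forms in $k$ variables and let $R\in\NN$. For every finite colouring of $\NN$ there is $x\in\NN^k$, with $x_k>R$ and $x_i>x_{i+1}^R$ for $i<k$, such that the numbers $F(x)$, $F\in\cF$, are positive integers of one colour.
\end{theorem}

Neither inequality in the definition can be dropped.

\begin{proposition}\label{sharp}
Let $I,J\subset[k]$ be disjoint and non-empty, with $\min I>\min J$ or $\max I>\max J$. Then the family consisting of $x_I+2x_J$ and all monic admissible forms with coefficients in $\{1,2\}$ is not partition regular.
\end{proposition}

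Theorem \ref{main general} follows quickly from the next statement, whose proof occupies most of the paper.

\begin{theorem}\label{leading}
Let $\cF$ be a finite family of monic proper admissible forms in $m$ variables, let $R\in\NN$ and let $c:\NN\to[r]$. There is $y\in\NN^m$, with $y_m>R$ and $y_i>y_{i+1}^R$ for $i<m$, such that $F(y)\in\NN$ and $c(F(y))=c(F^\flat(y))$ for all $F\in\cF$.
\end{theorem}

We use no result of \cite{O}, but we follow its architecture. Sums are counted with divisor weights, their colours are predicted by piecewise nilsequences, and the predictions are aligned with a probability that does not depend on their complexity. The ingredients of Sections \ref{nilpotent} and \ref{alignment} (comparison of progressions, a residue correction, lifting of cube symmetries and nilpotent recurrence) all have counterparts in \cite{O}. The successive rescalings go back to Alweiss \cite{A}.

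There are two main new points. First, we do not weight $xy+z$ so that it has a divisor of the size of $y$. We give it divisors that are smaller than all the variables, and choose their scales by an exhaustion argument (Lemma \ref{calibration}). The resulting model is still positive at almost every product of the corresponding colour. Second, we construct a measure invariant under rescaling of the variables by $\QQ_{>0}^m$. Averaging over rescalings removes unwanted weights (Lemma \ref{removal}). It also gives a counting theorem that separates forms such as $xy$, $xy+z$ and $x+y+z$ (Proposition \ref{counting}), by a multiplicative van der Corput argument in the spirit of \cite{BM,K}.

\section{Preliminaries and some useful results}

\subsection{Nilsequences}

Nilmanifolds are quotients $G/\Gamma$ with $G$ connected and simply connected. An $s$-step \emph{nilsequence} is a sequence $\phi(a^nx)$, where $G$ has step at most $s$, $a\in G$, $x\in G/\Gamma$ and $\phi$ is real and Lipschitz. Nilsequences on $\ZZ^D$ are defined using polynomial orbits. A family has \emph{bounded complexity} if the nilmanifold is fixed and the Lipschitz norms are bounded. For a filtration $H=H_0=H_1\supset H_2\supset\cdots$, the Host--Kra group $\HK^n(H)\leq H^{\{0,1\}^n}$ is generated by the elements equal to some $h\in H_j$ on a face of codimension $j$ and to the identity elsewhere. We use the following five results.

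\begin{theorem}[{\cite[Corollary 11.6]{GTlin}}]\label{direct}
If $f:[N]\to\RR$ has $\EE|f|\leq3$ and has correlation at least $\epsilon$ with an $s$-step nilsequence, then $\norm{f}_{U^{s+1}[N]}$ is bounded below in terms of $\epsilon$ and the complexity.
\end{theorem}

\begin{theorem}[{\cite{GTZ}, \cite[Theorem 5.1]{DK}}]\label{inverse}
Given $s$ and $\epsilon$, there are $\eta>0$ and a complexity bound with the following property. If $|f|\leq\nu$ on $[N]$, $\norm{\nu-1}_{U^{2s+2}[N]}\leq\eta$ and $\norm{f}_{U^{s+1}[N]}\geq\epsilon$, then $f$ has correlation at least $\eta$ with a $[-1,1]$-valued $s$-step nilsequence of that complexity.
\end{theorem}

\begin{theorem}[{\cite[Theorems 8.6 and 10.2]{GTorb}}, equal side lengths]\label{equi}
Let $G/\Gamma$ have an $M_0$-rational Mal'cev basis and let $p:\ZZ^D\to G$ be polynomial. The exponents below depend only on $D$, $\dim G$ and the degree, and on $B$ where indicated.
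\begin{enumerate}
\item[(a)] If $\delta\leq1/M_0$ and $p\Gamma$ is not $\delta$-equidistributed on $[N]^D$, there is a non-trivial horizontal character $\eta$ of size $\delta^{-O(1)}$ such that, for $\beta\neq0$, the coefficient of $x^\beta$ in $\eta\circ p$ is within $\delta^{-O(1)}N^{-|\beta|}$ of an integer.
\item[(b)] For every $B$ there are $M\in[M_0,M_0^{O_B(1)}]$ and a factorisation $p=\varepsilon p'\gamma$, where $\varepsilon$ is $(M,N)$-smooth, $\gamma$ is $M$-rational with period at most $M$ modulo $\Gamma$, and $p'$ is totally $M^{-B}$-equidistributed on $[N]^D$ in an $M$-rational subnilmanifold.
\end{enumerate}
\end{theorem}

The next statement is the limiting form of the irrational factorisation lemma and of the counting lemma for cubes. The system of cubes is translation invariant, so it has the flag property.

\begin{theorem}[{\cite[Section 2 and Theorem 1.11]{GTreg}}]\label{irrational}
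Let $p_N(t)=a_N^tx_N$ be orbits in a fixed $s$-step nilmanifold $G/\Gamma$, with $N\to\infty$. Along a subsequence, $p_N(t)=\varepsilon_N(t)p'_N(t)\gamma(t)\Gamma$, where $\varepsilon_N(\lfloor xN\rfloor)$ converges uniformly on $[0,1]$ to a continuous function $\varepsilon(x)$, $\gamma$ is rational and periodic, and $p_N'$ takes values in a fixed rational connected subgroup $H$ with a rational filtration satisfying $H_{s+1}=1$. Moreover, if $(t,u)\in\ZZ^{1+n}$ ranges over a fixed residue class in the $N$-dilate of a fixed box, the cubes $(p_N'(t+\omega\cdot u))_{\omega\in\{0,1\}^n}$ equidistribute in $\HK^n(H)$ modulo any lattice commensurable with the one induced by $\Gamma$.
\end{theorem}

\begin{theorem}[{\cite{L,BL}}]\label{vdW}
Let $a_1,\dots,a_n$ lie in a finitely coloured nilpotent group. There are $g$ in the group and $k\in\NN$ such that $g,a_1^kg,\dots,a_n^kg$ have one colour. By compactness, $(g,k)$ can be taken from a finite set depending only on the group, the $a_i$ and the number of colours.
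\end{theorem}

\subsection{The random variables}

Fix $m$, a colouring $c:\NN\to[r]$ and a non-principal ultrafilter on $\NN$. We write $1_C$ for the indicator of the colour class $C$. We use integer parameters $j_i$, $e_i$, $w$ and the iterated ultralimit
\[
\Lim=\lim_{j_m}\cdots\lim_{j_1}\ \lim_{e_1}\cdots\lim_{e_m}\ \lim_w .
\]
Thus each parameter may be assumed large in terms of those to its left. A quantity is $o(1)$ if its absolute value has $\Lim$ equal to zero.

Put $W=w!$ and $Z_j=2^{\lceil w(\log w)^j\rceil}$. For $j\geq3$, the number $Z_j$ exceeds any fixed power of $WZ_{j-1}$ once $w$ is large. An integer is \emph{rough} if it is coprime to $W$, \emph{smooth} if it divides a power of $W$, and \emph{tame} if its size is $Z_j^{O(1)}$ with $j$ independent of $w$. For tame $\Delta\neq0$,
\begin{equation}\label{sieve}
\sum_{p\mid\Delta,\ p>w}\frac1p=o(1).
\end{equation}
Indeed, the primes up to $\log|\Delta|\leq w(\log w)^{O(1)}$ contribute $o(1)$ by Mertens' theorem, and the others contribute at most $1/\log w$.

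For $j\geq3$ let $\fm_j$ be the probability measure proportional to $1/t$ on the rough integers $t\in[Z_j,Z_j^2]$. It has the following elementary properties.
\begin{itemize}
\item It gives mass at most $2/d$ to the multiples of any $d$.
\item It is equidistributed, with relative error $o(1)$, modulo rough numbers of size $Z_{j-1}^{O(1)}$. This persists after conditioning on a dyadic interval and a class modulo $W^{O(1)}$.
\item Translation by a multiple of $W$ of size $Z_{j-1}^{O(1)}$ changes it by $O(Z_j^{-1/2})$ in total variation.
\end{itemize}
Our random tuple $y$ is given by
\[
y_i=\sigma_it_i,\qquad t_i\sim\fm_{j_i},\qquad \sigma_i=W^{e_i}\prod_{p\leq\log w}p^{u_{i,p}},
\]
where the integers $u_{i,p}$ are uniform in $[0,\sqrt w)$ and all choices are independent. Any fixed power of the last product divides $W$. The law of $\sigma$ changes by $o(1)$ under multiplication by a fixed $\rho\in\QQ_{>0}^m$. We write $(F\circ\rho)(y)=F(\rho_1y_1,\dots,\rho_my_m)$.

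If $F$ is admissible with leading set $I$ and pivot $i$, then
\begin{equation}\label{shape}
F(y)=a_0\sigma_I(t_I+B),\qquad |B|\leq Z_{j_{i+1}}^{O(1)},
\end{equation}
where $B$ does not involve any $t_l$ with $l\in I$. Each term of $B$ is divisible by $W^b$, for any $b$ that depends only on the $j$'s and on $e_1,\dots,e_{\max I}$. This is where the two inequalities defining admissibility are used. In particular, $F(y)\in\NN$.

\subsection{Divisor weights}

For a tuple $\theta$ of at most $m$ integers $\theta_l\geq3$, let $d$ be a product of independent samples from the $\fm_{\theta_l}$, and put
\[
\nu_\theta(n)=\EE_d\,d\,1_{d\mid n}.
\]
A \emph{divisor weight} is a finite average of functions $\nu_\theta$. It is unchanged when $n$ is multiplied by a smooth number, and its random divisor satisfies
\begin{equation}\label{divisibility}
\PP(e\mid d)\leq(2m)^{\Omega(e)}/e .
\end{equation}
Let $i=\min I$, $Z=Z_{j_i}$ and $\theta=(j_l)_{l\in I\setminus\{i\}}$, and extend $\fm_{j_i}$ by the same formula beyond $Z^2$. For fixed $\epsilon>0$, the law of $t_I$ is supported in $[Z,Z^{2+\epsilon}]$, and
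\begin{equation}\label{product law}
\PP(t_I=n)\leq\nu_\theta(n)\fm_{j_i}(n),\quad\text{with equality on }[Z^{1+\epsilon},Z^2].
\end{equation}

\begin{lemma}\label{forms}
Let $n_1,\dots,n_q$ be independent random integers, and let $\nu_1,\dots,\nu_L$ be divisor weights with independent divisors $d_1,\dots,d_L$. Let $P_1,\dots,P_L$ be integer polynomials in the $n_i$, of degree at most one in each variable and non-zero modulo every prime $p>w$. Assume that each $n_i$ is equidistributed, with relative error $o(1)$, modulo the product of those $d_l$ for which $P_l$ involves $n_i$. Put $\Lambda=\prod_l\nu_l(P_l)$.
\begin{enumerate}
\item[(i)] $\EE\Lambda\leq w^{O(1)}$.
\item[(ii)] Suppose there is a tame $\Delta\neq0$ such that the $P_l$ are irreducible and pairwise non-proportional modulo every prime $p>w$ not dividing $\Delta$. Then $\EE\Lambda=1+o(1)$.
\item[(iii)] Suppose in addition that each $n_i$ has a law $\fm_j$, with $j$ above all the scales of the weights, conditioned on a dyadic interval and a class modulo $W^{O(1)}$. Then $\EE\,\Lambda1_{(n_1,n_2)>1}=o(1)$.
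\end{enumerate}
\end{lemma}

\begin{proof}
For $k=(k_1,\dots,k_L)$ let $\delta_p(k)$ be the density of points with $p^{k_l}\mid P_l$ for all $l$. Given the divisors, the expectation equals $(1+o(1))\prod_ld_l\prod_p\delta_p(k)$, where $k_l=v_p(d_l)$. Writing a polynomial as $\alpha n_1+\beta$ and inducting on $q$ gives
\[
\delta_p(k)\leq(K+1)^qp^{-K},\qquad K=\max_lk_l .
\]
By \eqref{divisibility}, $\EE\Lambda$ is at most a constant times $\prod_p\sum_k(2m)^{\sum k_l}\delta_p(k)$, where $p$ runs over tame primes. Each factor is $1+O(1/p)$, which proves (i).

For (ii), call $p$ exceptional if $p^2\mid\prod d_l$ or $p\mid(\Delta,\prod d_l)$. If $p\nmid\Delta$, each $P_l$ vanishes modulo $p$ with density $1/p+O(p^{-2})$, since it has the form $\alpha n_i+\beta$ with $\alpha,\beta$ coprime. Two of the $P_l$ vanish together with density $O(p^{-2})$. By \eqref{sieve}, the non-exceptional primes therefore contribute a factor $1+o(1)$. Sum over the exceptional parts of the $d_l$ using \eqref{divisibility}. The tuples having an exceptional prime contribute at most a constant times
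\[
\prod_{p>w}\bigl(1+O(p^{-2})+O(1_{p\mid\Delta}/p)\bigr)-1=o(1).
\]
Their probability is also $o(1)$, and (ii) follows.

For (iii), impose that a given prime $w<p\leq w^C$ divides $n_1$ and $n_2$. The factor at $p$ becomes $O(p^{-2})$ and the other factors have bounded product. These primes thus contribute $o(1)$. A common prime above $w^C$ has unweighted probability $O(w^{-C})$. For large $C$ this is negligible, by Cauchy--Schwarz and (i) applied to $\Lambda^2$.
\end{proof}

We will often use the last argument: by (i), an event whose unweighted probability is smaller than every power of $1/w$ can be discarded, and so can a total variation error of that size.

A proper admissible form is irreducible modulo every large prime, because its monomials have disjoint supports. Our polynomials will be such forms or single variables, subjected to smooth rescalings and tame translations. For these the hypothesis of (ii) holds as soon as they are pairwise non-proportional over $\QQ$: take for $\Delta$ a product of non-zero minors of their coefficients. For example, expanding the Gowers norm and discarding the degenerate cubes gives, for every fixed $s$,
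\begin{equation}\label{pseudorandom}
\norm{\nu-1}_{U^s}=o(1)
\end{equation}
on every tame progression with smooth difference and length at least $Z_\beta$, if $\beta$ is above the scales of $\nu$.

Suppose that a divisor weight $\nu_I$, with scales independent of the parameters, has been chosen for each $I\subset[m]$. For a finite set $\cG$ of monic proper admissible forms put
\[
K_\cG(y)=\prod_{F\in\cG}\nu_{I(F)}(F(y)).
\]
By Lemma \ref{forms}, $\EE_tK_\cG=1+o(1)$ uniformly in $\sigma$.

\begin{lemma}\label{removal}
Let $J_1,\dots,J_q\subset[m]$ be disjoint, and let $\cG'$ consist of the forms in $\cG$ that are polynomials in $y_{J_1},\dots,y_{J_q}$. If $\Phi$ is a bounded function of $t$ and $\sigma_{J_1},\dots,\sigma_{J_q}$, then
\[
\EE K_\cG\Phi=\EE K_{\cG'}\Phi+o(1).
\]
\end{lemma}

\begin{proof}
If $I,I'$ are disjoint and $1_I-1_{I'}$ lies in the span of the vectors $1_{J_a}$, then $I$ and $I'$ are unions of sets $J_a$. Hence there is $v\in\ZZ^m$, orthogonal to all the $1_{J_a}$, such that every $F\in\cG\setminus\cG'$ has two monomials of different $v$-degree.

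Let $u=\prod_{p\leq\log w}p^{u_p}$, with independent $u_p$ uniform in $[0,w^{1/3})$, and put $u^v=(u^{v_1},\dots,u^{v_m})$. Replacing $\sigma$ by $u^v\sigma$ changes its law by $o(1)$ and does not change $K_{\cG'}\Phi$. With $K''=K_{\cG\setminus\cG'}$, it is therefore enough to show that
\[
\EE\,K_{\cG'}(y)\bigl(\EE_uK''(u^vy)-1\bigr)^2=o(1).
\]
Expand the square using two samples $u,u'$. The forms that appear are pairwise non-proportional unless $u/u'$ takes one of $O(1)$ values. That event has probability $O(w^{-\pi(\log w)/3})$, so Lemma \ref{forms}(i) and (ii) finish the proof.
\end{proof}

\section{Nilsequence models for the colours}\label{models}

Fix a non-empty $I\subset[m-1]$ and let $i=\min I$. An \emph{$I$-function} is a function $f:\NN\to\RR$ that may depend on $w$, $j_i$ and $e_1,\dots,e_{\max I}$, but on no other parameter. Put
\[
\EE_If=\Lim\EE f(\sigma_It_i).
\]
A \emph{cell of shape $(b,h)$} is a progression
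\[
\{\sigma n:\ n\equiv a\ (\mathrm{mod}\ W^b),\ qZ_h<n\leq(q+1)Z_h\},
\]
with $\sigma$ smooth and $a$ rough. These cells partition $\NN$, and the partition gets finer as $b$ increases or $h$ decreases.

Let $\cN_I^s$ be the set of $I$-functions whose restrictions to the cells of some shape $(b,h)$ are $s$-step nilsequences of bounded complexity. Here $b$ and $h$ may depend on $j_i,e_1,\dots,e_{\max I}$, subject to $h<j_i$ and $\Lim h=\infty$, while the complexity bound is independent of all parameters. The set $\cN_I^s$ is an algebra, closed under composition with Lipschitz functions. Its uniform closure is the algebra of continuous functions on a compact space, on which $\EE_I$ defines a probability measure. The integrals and $L^1$ norms in this section refer to that measure.

Let $\nu$ be a divisor weight with fixed scales. By \eqref{pseudorandom} and Theorem \ref{direct}, applied on each cell,
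\begin{equation}\label{orthogonal}
\EE_I(\nu\psi)=\EE_I\psi\qquad(\psi\in\cN_I^s).
\end{equation}
The functional $\psi\mapsto\EE_I(\nu1_C\psi)$ is thus positive and dominated by $\EE_I$. So there is a measurable function $0\leq\gamma^s_{\nu,C}\leq1$ with
\[
\EE_I(\nu1_C\psi)=\int\gamma^s_{\nu,C}\,\psi\qquad(\psi\in\cN_I^s).
\]

The next lemma lets a single weight stand in for tails of every size, including tails far above its own scales.

\begin{lemma}\label{calibration}
Given $\epsilon>0$ and $s_0$, there are a divisor weight $\nu_I$ and $\tau>0$ such that
\[
\int\gamma^s_{\nu_\theta,C}\,1[\gamma^s_{\nu_I,C}<4\tau]<\epsilon
\]
for every tuple $\theta$, every colour $C$ and every $s\leq s_0$.
\end{lemma}

\begin{proof}
There are countably many tuples $\theta$. For each $s$ and $C$, finitely many of the sets $\{\gamma^s_{\nu_\theta,C}>0\}$ cover the union of all of them up to measure $\epsilon/2$. Let $\nu_I$ be the average of all the weights selected in this way. Since $\gamma^s_{\nu,C}$ is linear in $\nu$, it remains to choose $\tau$ so that each set $\{0<\gamma^s_{\nu_I,C}<4\tau\}$ has measure less than $\epsilon/2$.
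\end{proof}

Put $\beta=j_m-1$ and $\Xi=W^{2e_m}$. For an $I$-function $f$ bounded in absolute value by a divisor weight, define
\[
\norm{f}_{I,s}^{2^{s+1}}=\Lim\ \EE\ \EE_{k^0,k^1\in[Z_\beta]^{s+1}}\prod_{\omega\in\{0,1\}^{s+1}}f\Bigl(\sigma_I\Bigl(t_i+\Xi\sum_ak_a^{\omega_a}\Bigr)\Bigr).
\]

\begin{lemma}\label{uniform}
If $g_n\in\cN_I^s$ take values in $[0,1]$ and converge to $\gamma^s_{\nu,C}$ in $L^1$, then $\norm{\nu(1_C-g_n)}_{I,s}\to0$.
\end{lemma}

\begin{proof}
Put $f=\nu(1_C-g_n)$ and suppose that $\norm{f}_{I,s}\geq\kappa$. Cut the range of $t_i$ by classes modulo $\Xi$ and by intervals of a fixed dyadic length, obtaining progressions of length $N\asymp Z_\beta/\epsilon$. By Lemma \ref{forms}, cubes that leave their progression contribute $O_s(\epsilon)$. For the others, expand the law of each $k^1_a-k^0_a$ as a Fourier integral and apply the Gowers--Cauchy--Schwarz inequality. This gives
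\[
\kappa^{2^{s+1}}\ll_s\epsilon+\epsilon^{-s-1}\Lim\EE\norm{f}_{U^{s+1}[N]}^{2^{s+1}},
\]
where the average is over $\sigma_I$ and the progressions. Take $\epsilon$ small in terms of $\kappa$. The norms on the right are bounded, by \eqref{pseudorandom}. Theorem \ref{inverse} now gives a $[-1,1]$-valued function $\psi$ with $\Lim\EE(f\psi)(\sigma_It_i)\geq\kappa'$, which is a nilsequence on each cell of shape $(2e_m,\beta)$. Both $\kappa'>0$ and the complexity depend only on $\kappa$ and $s$.

This $\psi$ depends on $e_m$ and $j_m$, and we remove that dependence. For each $(j_i,e_1,\dots,e_{\max I})$, take the largest $h<j_i$ for which there are $b$ and a $[-1,1]$-valued function $\psi'$, of this complexity on the cells of shape $(b,h)$, with $\lim_w\EE(f\psi')(\sigma_It_i)\geq\kappa'/2$. Put $\psi'=0$ if there is no such $h$. The limit in $\beta$ is the outermost one, so $\Lim h=\infty$ and $\psi'\in\cN_I^s$. By \eqref{orthogonal},
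\[
\kappa'/2\leq\EE_I(f\psi')=\int(\gamma^s_{\nu,C}-g_n)\psi'\leq\norm{\gamma^s_{\nu,C}-g_n}_1 ,
\]
which fails for large $n$.
\end{proof}

\section{An invariant measure and a counting theorem}\label{count}

Throughout this section the weights $\nu_I$ are fixed.

\begin{lemma}\label{vN}
Let $P_1,\dots,P_J$ be pairwise non-proportional proper admissible forms with the same monomials and leading set $I$. Suppose that their monic multiples lie in $\cG$. Let $\phi_1,\dots,\phi_J$ be $I$-functions bounded by $1$. If $J=1$, then $\Lim\EE K_\cG\,\phi_1(P_1(y))=\EE_I(\nu_I\phi_1)$. If $J=s+2$, then
\[
\Bigl|\Lim\EE K_\cG\prod_a\phi_a(P_a(y))\Bigr|\leq\norm{\nu_I\phi_1}_{I,s}.
\]
\end{lemma}

\begin{proof}
Let the monomials be $Y_b=y_{I_b}$, $0\leq b\leq l$. By Lemma \ref{removal} we may assume that all forms in $\cG$ are polynomials in $Y=(Y_b)$. Fix $\sigma$. By \eqref{product law} we may replace the $t_{I_b}$ by independent variables $n_b$ distributed like $t_{\min I_b}$, if we insert the corresponding divisor weights at the $Y_b$. Lemma \ref{forms}(ii) bounds the contribution of the end ranges by $O(\epsilon)$, and $\epsilon$ is arbitrary. The weight inserted at $Y_b$ involves only $n_b$, and its scales lie below that of $n_b$, so the equidistribution hypothesis of Lemma \ref{forms} holds throughout. The average becomes
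\[
\EE_n\,\Lambda(Y)\prod_af_a(P_a(Y)),\qquad f_a=\nu_I\phi_a,
\]
where the $P_a$ are now linear forms and $\Lambda$ is the product of the remaining weights.

For each $a$ choose a rational vector $v_a\in\ker P_a$ such that no other polynomial present, including the $Y_b$, is invariant under translation by $v_a$. This is possible because a polynomial invariant under all of $\ker P_a$ is a function of $P_a$. For $a\geq2$, normalise $v_a$ so that $P_1(v_a)=a_0$, the leading coefficient of $P_1$. Translating $Y$ by $\sigma_I\Xi k_av_a$, with $k_a\in[Z_\beta]$, moves each $n_b$ by a multiple of $W$ of size $Z_\beta^{O(1)}$. It therefore changes our averages by $o(1)$.

Insert these translations for $a=2,\dots,J$. The factor $f_a(P_a)$ does not depend on $k_a$. Apply Cauchy--Schwarz successively in $k_2,\dots,k_J$, each time bounding the copies of $f_a$ by copies of $\nu_I$ and doubling $k_a$. In all the products of weights that arise, the polynomials are pairwise non-proportional unless the $k$'s satisfy a non-trivial polynomial equation of bounded degree. For translates of different polynomials this is seen at $k=0$. For translates of one polynomial it follows from the choice of the $v_a$. The exceptional $k$'s have probability $O(1/Z_\beta)$, so by Lemma \ref{forms} each such product has mean $1+o(1)$. The $2^{J-1}$-th power of the average is thus bounded, up to $o(1)$, by
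\[
\EE_{n,k^0,k^1}\,\Lambda'\prod_{\omega\in\{0,1\}^{J-1}}f_1\Bigl(P_1(Y)+a_0\sigma_I\Xi\sum_{a\geq2}k_a^{\omega_a}\Bigr),
\]
where $\Lambda'$ collects all other weights. When $J=1$ this is the average itself.

Now translate by $\sigma_I\Xi k_1v_1$, which moves only $\Lambda'$. By Lemma \ref{forms}, $(\EE_{k_1}\Lambda'-1)^2$ has mean $o(1)$ against the weights majorising the copies of $f_1$. So $\Lambda'$ may be replaced by $1$. Finally, $P_1(Y)=a_0\sigma_I(n_0+B)$ with $B$ as in \eqref{shape}. The invariance properties of $\fm_{j_i}$ and $\sigma$ allow us to drop $B$ and $a_0$.
\end{proof}

Fix a countable collection of functions $g$ from the algebras $\cN_I^s$. The \emph{observables} are the random variables $c(F(y))$ and $g(F(y))$, where $F$ is any admissible form and $g$ belongs to an algebra with $I=I(F)$. We abbreviate them to $c(F)$ and $g(F)$. Their joint law lives on a compact metrisable product space, on which $\QQ_{>0}^m$ acts through $F\mapsto F\circ\rho$.

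Let $\mu_\cG$ be the weak $\Lim$ of this law under the weight $K_\cG$. Each $\rho$ sends $\mu_\cG$ to the measure attached to a rescaled family. Hence the closed convex hull of the limit points of $\mu_\cG$, as $\cG$ increases through all finite sets, is invariant under the action. By the Markov--Kakutani theorem it contains an invariant probability measure, which we call $\mu$. Any closed convex condition satisfied by $\mu_\cG$ for all large $\cG$ is satisfied by $\mu$. In particular, Lemma \ref{vN} holds for $\mu$ and continuous functions of the observables.

\begin{proposition}\label{counting}
Let $\cF$ be a finite family of monic proper admissible forms. There are integers $s_F$, depending only on $\cF$ and $m$, with the following property. For $F\in\cF$ and $C\in[r]$, let $g_{F,C,n}\in\cN^{s_F}_{I(F)}$ be $[0,1]$-valued functions in our collection that converge in $L^1$ to $\gamma^{s_F}_{\nu_{I(F)},C}$. Then $g_{F,C,n}(F)$ converges in $L^1(\mu)$ to a limit $G_{F,C}$, and
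\[
\mu\bigl(c(F)=c(F^\flat)\text{ for all }F\in\cF\bigr)=\int\prod_{F\in\cF}G_{F,c(F^\flat)}\,d\mu .
\]
\end{proposition}

\begin{proof}
By the case $J=1$ of Lemma \ref{vN} and \eqref{orthogonal},
\begin{equation}\label{isometry}
\norm{g(F)-g'(F)}_{L^1(\mu)}=\norm{g-g'}_1 ,
\end{equation}
which gives the convergence. Define $s_F$ by downward induction on the number of monomials of $F$, by
\[
s_F=2^{s'+1}\,2^{2^m+|\cF|}\,|\cF|,
\]
where $s'$ is the largest value of $s_{F'}$ over forms with more monomials, or $1$ if there are none.

Fix the colours of all the monomials $y_I$. We replace the indicators $1_C(F)$ by $G_{F,C}$ one at a time, starting with the forms that have most monomials. When the turn of $F$ comes, each other factor is attached to a form or monomial $F'$ of one of three kinds:
\begin{enumerate}
\item $F$ is not a polynomial in the monomials of $F'$;
\item $F'$ has the same monomials as $F$;
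\item $F$ is a polynomial in the monomials of $F'$, and $F'$ has more monomials than $F$.
\end{enumerate}
Factors of the third kind have already been replaced. At the cost of an arbitrarily small error, we replace every $G_{F',C'}$ already present by a fixed approximant. We must then show that the integral of $(1_C-g_{F,C,n})(F)$ against the other factors tends to zero as $n\to\infty$. Let $\Theta$ be the product of $(1_C-g_{F,C,n})(F)$ and the factors of the second kind, and let $\Psi$ be the product of those of the third kind.

\emph{Factors of the first kind.} There are $q\leq2^m+|\cF|$ of these. As in Lemma \ref{removal}, the $a$-th one is invariant under a group of rescalings $u^{v_a}$ for which two monomials of $F$ have different $v_a$-degree. By the invariance of $\mu$ and $q$ applications of Cauchy--Schwarz, the $2^q$-th power of our integral is at most
\[
\EE_{u^0,u^1\in[N]^q}\int\Theta'\Psi'\,d\mu,\qquad \Theta'=\prod_{\omega\in\{0,1\}^q}\Theta\circ\prod_a(u_a^{\omega_a})^{v_a},
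\]
with $\Psi'$ defined in the same way. For all but a proportion $O(1/N)$ of the $(u^0,u^1)$, the forms in $\Theta'$ are pairwise non-proportional. It suffices to show, for each such choice, that $\int\Theta'\Psi'\,d\mu\to0$ as $n\to\infty$.

\emph{Factors of the third kind.} Let $y_v$ be a variable in a non-leading monomial of $F$. It does not occur in the leading term of any $F'$ of the third kind. Otherwise that leading term would divide this monomial of $F$, and the pivot of $F'$ would be larger than the pivot of $F$, whose variable occurs in $F'$.

Let $\Theta'_k$ and $\Psi'_k$ be the results of replacing $y_v$ by $ky_v$, for $k\in[H]$. By \eqref{shape}, the argument of each model in $\Psi'_k$ runs through a progression inside a single cell. The only exception is when it is close to the end of a cell, which has unweighted probability $O(Z_h^{-1/2})$ and can be discarded. So, $\mu$-almost surely, $(\Psi'_k)_{k\in[H]}$ is a limit of $s'$-step nilsequences, of complexity independent of $H$ and $n$. Since
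\[
\int\Theta'\Psi'\,d\mu=\int\EE_{k\in[H]}\Theta'_k\Psi'_k\,d\mu,
\]
Theorem \ref{direct} reduces our task to proving that
\[
\lim_{H\to\infty}\limsup_{n\to\infty}\int\norm{k\mapsto\Theta'_k}_{U^{s'+1}[H]}^{2^{s'+1}}d\mu=0 .
\]
Expand the norm. All but a proportion $O(1/H)$ of the cubes give a product over at most $s_F$ pairwise non-proportional forms with the same monomials as $F$. Pad this to $s_F+2$ forms with constant functions. Lemma \ref{vN} bounds its integral by $\norm{\nu_{I(F)}(1_C-g_{F,C,n})}_{I(F),s_F}$, which tends to zero by Lemma \ref{uniform}.
\end{proof}

\section{Three lemmas on nilpotent groups}\label{nilpotent}

\begin{lemma}\label{dilation}
Given $D$, $\epsilon$ and a complexity bound, there is $J$ with the following property. Let $\Theta$ be a nilsequence on $\ZZ^D$ of that complexity, let $A_1,\dots,A_J\in\NN$ be pairwise coprime, let $b_1,\dots,b_J\in\ZZ^D$ and let $N\geq(2\max_jA_j)^J$. Then, for some $j$, the averages of $\Theta$ over $[N]^D$ and over $[N]^D\cap(b_j+A_j\ZZ^D)$ differ by at most $\epsilon$.
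\end{lemma}

\begin{proof}
Apply Theorem \ref{equi}(b) with $M_0\geq1/\epsilon$ and $B$ large, and let $q$ be the period. Cut $[N]^D$ into cubes of side $N/M^{O(1)}$ and these into classes modulo $q$. On each piece $\Theta$ is within $\epsilon/4$ of a function of $p'$ with Lipschitz norm $M^{O(1)}$. Discard the at most $M$ indices with $(A_j,q)>1$. The other cosets meet all pieces in almost the same proportion.

If the conclusion fails for such a $j$, then on some piece $p'$ is not $M^{-O(1)}$-equidistributed along the coset, and Theorem \ref{equi}(a) gives a character $\eta$ of size $M^{O(1)}$. If $J$ is large and the conclusion fails for all $j$, two coprime moduli $A,A'$ give the same piece and the same $\eta$. Let $x_0$ be the corner of the piece and put $P(x)=\eta(p'(x_0+qx))$. For some $b\in[0,A)^D$ and all $\beta\neq0$, the coefficient of $x^\beta$ in $P(b+Ax)$ is within $M^{O(1)}(A/N)^{|\beta|}$ of an integer. The same holds for $A'$.

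A top-degree coefficient of $P$ is therefore within $M^{O(1)}N^{-|\beta|}$ both of a fraction with denominator $A^{|\beta|}$ and of a fraction with denominator $A'^{|\beta|}$. As $N$ is large, these fractions coincide, so they are integers. Subtracting that monomial from $P$ preserves the hypotheses. By descending induction, every non-constant coefficient of $P$ is within $M^{O(1)}N^{-|\beta|}$ of an integer. Thus $\eta\circ p'$ is almost constant on a product of progressions of length $N/M^{O(1)}$. For large $B$ this contradicts total equidistribution.
\end{proof}

\begin{lemma}\label{lifting}
Let $X=\prod_\alpha X_\alpha$ be a finite product of nilmanifolds $X_\alpha=G_\alpha/\Gamma_\alpha$, with projections $\pi_\alpha$. Let $T_\alpha$ be an automorphism of $G_\alpha$ preserving $\Gamma_\alpha$. Let $H\leq\prod G_\alpha$ have a filtration by closed connected subgroups with $H_{s+1}=1$, and let $x\in X$. Suppose that for all $n\geq1$ the orbit $\HK^n(H)(x,\dots,x)$ is closed, and that its image under each $\pi_\alpha$ is preserved by applying $T_\alpha$ on the face $\omega_n=1$. Then there is a nilpotent group $\mathcal T$ of permutations of $H$, of step at most $s$, that contains the left translations and elements $\widetilde T_\alpha$ with
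\[
\pi_\alpha(\widetilde T_\alpha(h)x)=T_\alpha\pi_\alpha(hx)\qquad(h\in H).
\]
\end{lemma}

\begin{proof}
Identify $H$ with its Lie algebra $\fh$. Choose coordinates adapted to the filtration, and give degree $j$ to those belonging to $\fh_j/\fh_{j+1}$. Let $\mathcal T(\fh)$ be the group of maps that add to each coordinate a polynomial of strictly smaller weighted degree. It acts faithfully on the polynomials of degree at most $s$, and trivially on the $s+1$ quotients of their degree filtration. So it is nilpotent of step at most $s$. By the Baker--Campbell--Hausdorff formula it contains the left and right translations. We take $\mathcal T=\mathcal T(\fh)$.

Fix $\alpha$, and give $H'=\pi_\alpha H$ the image filtration. The face map is an automorphism preserving a closed orbit of $\HK^n(H')$, so it preserves the Lie algebra of $\HK^n(H')$. The case $n=1$ shows that $T_\alpha H'=H'$ and that $T_\alpha\pi_\alpha x=b\,\pi_\alpha x$ for some $b\in H'$. For $v\in\fh'_j$, take $n=j+1$ and the vector equal to $v$ on the edge $\omega_1=\dots=\omega_j=1$ and to zero elsewhere. The face map changes this vector by $T_\alpha v-v$ at a single vertex. Hence $T_\alpha v-v\in\fh'_{j+1}$.

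It follows that $T'(h)=T_\alpha(h)b$ belongs to $\mathcal T(\fh')$, and it satisfies $T'(h)\pi_\alpha x=T_\alpha(h\,\pi_\alpha x)$. Choose a linear section $\iota:\fh'\to\fh$ of $\pi_\alpha$ with $\iota(\fh'_j)\subset\fh_j$. Then
\[
\widetilde T_\alpha(v)=v+\iota\bigl(T'(\pi_\alpha v)-\pi_\alpha v\bigr)
\]
belongs to $\mathcal T(\fh)$ and projects to $T'$.
\end{proof}

For the third lemma, let $\cF$ be a finite indexed family of proper admissible forms. Build each $F\in\cF$ from $F^\flat$ by adding its other terms in increasing order of their largest index. A \emph{step} is a triple $(F,G,V)$, where $G$ is a partial sum and $V$ is the next term. Its \emph{stage} $v$ is the largest index in $V$. By admissibility, $G$ involves only indices smaller than $v$. For each step and each $\rho\in\NN^m$ we form the label
\[
\alpha=(F,G,V,\rho_{<v}),\qquad\rho_{<v}=(\rho_1,\dots,\rho_{v-1},1,\dots,1),
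\]
and we introduce one symbol $S_\alpha$ for each label.

\begin{lemma}\label{Ramsey}
Given $\cF$, $r$ and $s$, there is a finite set $\cH$ of pairs $(\rho,U)$, with $\rho\in\NN^m$ and $U$ a group word in the $S_\alpha$, with the following property. Let the $S_\alpha$ be permutations of a set that generate a nilpotent group of step at most $s$, and let $\chi_\alpha$ be $2^r$-colourings of this set. Then for each point $\xi$ there is $(\rho,U)\in\cH$ such that
\begin{equation}\label{return}
\chi_\alpha(S_\alpha^{\rho_v}U\xi)=\chi_\alpha(U\xi),\qquad\alpha=(F,G,V,\rho_{<v}),
\end{equation}
for every step $(F,G,V)$, where $v$ is its stage.
\end{lemma}

\begin{proof}
We construct a set $\cH_v$ that works for the steps of stage at most $v$, starting from $\cH_1=\{(\mathbf 1,\mathrm{id})\}$. Given $\cH_{v-1}$ and $\xi$, colour an element $g$ of the free $s$-step nilpotent group on the $S_\alpha$ by the tuple $(\chi_\alpha(Ug\xi))$. Here $(\rho,U)$ runs over $\cH_{v-1}$, and $\alpha$ runs over the labels of stage $v$ formed with $\rho$. Apply Theorem \ref{vdW} to the elements $U^{-1}S_\alpha U$. It gives $(g,k)$, from a fixed finite set, with $\chi_\alpha(S_\alpha^kUg\xi)=\chi_\alpha(Ug\xi)$ for all of these choices.

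Now choose $(\rho,U)\in\cH_{v-1}$ for the point $g\xi$, replace $\rho_v$ by $k$, and replace $U$ by $Ug$. The conditions of earlier stages do not involve $\rho_v$, so they still hold. Let $\cH_v$ be the finite set of all pairs that can arise in this way.
\end{proof}

\section{Aligning the models}\label{alignment}

Let $\cF$ be a finite indexed family of proper admissible forms. Attach to each $F$ functions $g_{F,C}\in\cN^s_{I(F)}$, $C\in[r]$, from our collection, and fix $\tau>0$. A rescaled form $F\circ\rho$ inherits the functions of $F$. Let $\mathcal A(\cF)$ be the closed event that
\[
g_{F,C}(F^\flat)>2\tau\ \Longrightarrow\ g_{F,C}(F)\geq2\tau\qquad\text{for all }F\in\cF,\ C\in[r].
\]

\begin{proposition}\label{aligned}
We have $\mu(\mathcal A(\cF))\geq\delta$, where $\delta>0$ depends only on $\cF$, $r$ and $s$.
\end{proposition}

It is essential that $\delta$ does not depend on the weights, on $\tau$ or on the complexity of the models. We first treat a single pivot.

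\begin{lemma}\label{one pivot}
Suppose that all forms in $\cF$ have pivot $i$, and let $\cH$ be given by Lemma \ref{Ramsey}. If $E$ is an event determined by the observables with pivot larger than $i$, then
\[
\sum_{(\rho,U)\in\cH}\mu\bigl(E\cap\mathcal A(\cF\circ\rho)\bigr)\geq\mu(E).
\]
\end{lemma}

\begin{proof}
Let $\Phi\geq0$ be a continuous function of finitely many observables with pivot larger than $i$. Let $\phi_\rho\geq1_{\mathcal A(\cF\circ\rho)}$ be Lipschitz functions of the model values that define these events. By approximation, it is enough to prove for each $\cG$ that
\begin{equation}\label{goal}
\Lim\EE K_\cG\Phi\sum_{(\rho,U)\in\cH}\phi_\rho\geq\Lim\EE K_\cG\Phi .
\end{equation}
Choose a shape $(b,h)$ and a nilmanifold $G_*/\Gamma_*$ such that, on each cell, all the models are functions of one linear orbit in $G_*/\Gamma_*$. Put
\[
Q=W^b,\qquad N_0=Z_{h-3},\qquad N_1=Z_{h-2},\qquad N=Z_{h-1}.
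\]
We may assume that $h-3>j_{i+1}$. We may also write $t_i=t_0+Qt$, with $t_0\sim\fm_{j_i}$ and $t$ uniform in $[N]$. We discard the negligible event that, for some leading set $I$, the number $t_0t_{I\setminus\{i\}}$ lies within $Z_h^{1/2}$ of a multiple of $Z_h$.

\emph{Step 1: removing weights.} By Lemma \ref{removal} we may drop the weights with pivot smaller than $i$. Write what remains as $K_iK_{>i}$, according to the pivot. Expanding the norm and applying Lemma \ref{forms} for fixed cube differences gives
\[
\EE K_{>i}\norm{t\mapsto K_i-1}_{U^{s+1}[N]}^{2^{s+1}}=o(1).
\]
In particular $\EE K_{>i}|\EE_tK_i-1|=o(1)$. Each $\phi_\rho$ is an $s$-step nilsequence in $t$ of bounded complexity. By Theorem \ref{direct} we may therefore replace $K_i$ by $1$ on both sides of \eqref{goal}.

\emph{Step 2: the orbit.} Let $\mathcal S$ be the finite set of labels that occur in the words of $\cH$ or in \eqref{return}. For $\alpha=(F,G,V,\rho_{<v})\in\mathcal S$ and $I=I(F)$, equation \eqref{shape} gives
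\[
(G+kV)(\rho_{<v}y)=\sigma_\alpha(A_\alpha t_i+B_\alpha+kV_\alpha),\qquad A_\alpha=t_{I\setminus\{i\}}.
\]
Here $\sigma_\alpha$ is smooth, and $B_\alpha,V_\alpha$ are multiples of $W$ that involve no $t_l$ with $l\in I$. Choose integers $c_\alpha\in[QWN_1]$ independently and uniformly, subject to
\[
D_\alpha:=V_\alpha-A_\alpha c_\alpha\equiv0\pmod{QW}.
\]
For $z\in\ZZ^{\mathcal S}$ put $n_{\alpha,z}(t)=A_\alpha(t_0+Qt+z\cdot\mathbf c)+B_\alpha$, where $\mathbf c=(c_\alpha)$. If $\mathbf e_\alpha$ denotes a unit vector, then
\begin{equation}\label{correction}
n_{\alpha,z}(t)+kV_\alpha=n_{\alpha,z+k\mathbf e_\alpha}(t)+kD_\alpha .
\end{equation}
Let $z(U)\in\ZZ^{\mathcal S}$ be the vector of exponent sums of a word $U$. Let $\mathcal Z$ be a finite set containing $z(U)$ and $z(U)+\rho_v\mathbf e_\alpha$ for all $(\rho,U)\in\cH$, all $v$ and all $\alpha\in\mathcal S$.

Let $X_*$ be the nilmanifold of polynomial sequences $\ZZ\to G_*$, for the lower central series, modulo the $\Gamma_*$-valued ones. It has step at most $s$, and the shift of sequences is an automorphism of it. For fixed $\alpha$ and $z$, the numbers $\sigma_\alpha(n_{\alpha,z}(t)+kD_\alpha)$ with $t=O(N)$ and $k=O(1)$ lie in one cell. The orbit of that cell, evaluated at these numbers and viewed as a sequence in $k$, defines a point $p_{\alpha,z}(t)\in X_*$. Put
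\[
X_\alpha=X_*^{\mathcal Z},\qquad p_\alpha=(p_{\alpha,z})_{z\in\mathcal Z},\qquad X=\prod_{\alpha\in\mathcal S}X_\alpha,\qquad p=(p_\alpha)_{\alpha\in\mathcal S}.
\]
Then $p(t)$ is a linear orbit in $X$. Let $T_\alpha$ be the simultaneous shift on $X_\alpha$. Applying it to $p_\alpha(t)$ amounts to adding $D_\alpha$ to every $n_{\alpha,z}(t)$.

\emph{Step 3: symmetry of the cubes.} Fix $\alpha$, an integer $n\geq1$, a Lipschitz function $\phi$ on $X_\alpha^{\{0,1\}^n}$, a box in $[-1,1]^{1+n}$ and a residue class to a fixed modulus. Average $\phi$ over the cubes $(p_\alpha(t+\omega\cdot u))_\omega$, with $(t,u)$ in that class and in the $N$-dilate of the box. Let $\Delta$ be the change in this average when $T_\alpha$ is applied on the face $\omega_n=1$. We claim that
\begin{equation}\label{face}
\EE K_{>i}\Delta^2=o(1).
\end{equation}

Write $A=A_\alpha$ and let $I$ be the leading set of $\alpha$. Let $\mathcal D$ consist of $\sigma$, the variables $t_l$ with $l>i$ and $l\notin I$, and the dyadic intervals and classes modulo $QW$ of the $t_l$ with $l\in I\setminus\{i\}$. These data determine $B_\alpha$, $V_\alpha$ and $\mathbf c$ modulo $QW$, and they determine $A$ up to a factor $2^m$. On expanding the square, $\EE_{\mathbf c}\Delta^2$ becomes the average of a bounded function $\Theta$ of the vector
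\[
A\cdot(t_0+Qt,\ Qu,\ t_0+Qt',\ Qu',\ \mathbf c)\in\ZZ^D,
\]
and $\Theta$ depends only on $\mathcal D$. This vector ranges over $\mathcal B\cap A\ZZ^D$, where $\mathcal B$ is a box intersected with a union of classes modulo $QW$.

Cut each class of $\ZZ^D$ modulo $QW$ into small cubes with $N_0$ points on a side. All but a negligible part of $\mathcal B$ is a union of small cubes, on each of which $\Theta$ is a nilsequence of bounded complexity. Call $A$ \emph{bad} for such a cube if restricting to $A\ZZ^D$ changes the average of $\Theta$ by more than $\epsilon$. By Lemma \ref{dilation}, no $J$ pairwise coprime values are all bad for one cube.

Write $K_{>i}=K'K''$, where $K''$ contains the weights that involve some $t_l$ with $l\in I$. First choose the small cube at random according to a law that depends only on $\mathcal D$. Take $J$ copies of $(t_l)_{l\in I\setminus\{i\}}$ that are independent given $\mathcal D$. By Lemma \ref{forms}(iii),
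\[
\EE K'\,\EE\bigl(K''1_{A\text{ bad}}\mid\mathcal D,\text{cube}\bigr)^J
\leq\EE K'K_1''\cdots K_J''\,1[A_1,\dots,A_J\text{ not pairwise coprime}]=o(1).
\]
H\"older's inequality gives $\EE K_{>i}1_{A\text{ bad}}=o(1)$. The law of a random small cube in $\mathcal B$ does depend on $A$. However, $At_0$ is logarithmically distributed and the sides of $\mathcal B$ are fixed up to a bounded factor, so this law is at most a constant times a law that depends only on $\mathcal D$. Hence we may replace $\mathcal B\cap A\ZZ^D$ by $\mathcal B$.

On $\mathcal B$, fix the coordinates corresponding to $A\mathbf c$. The face map translates the coordinate corresponding to $AQu_n$ by $D_\alpha$. This is a multiple of $QW$ of size at most $N_1^2$, while that side of $\mathcal B$ has length $\gg N$. So the average of $\Theta$ over $\mathcal B$ is $o(1)$, and \eqref{face} follows.

\emph{Step 4: conclusion.} The $c_\alpha$ are multiples of $W$, so translating $t_i$ by $z\cdot\mathbf c$ changes its law negligibly. To prove \eqref{goal} it thus suffices to show, for each $\epsilon>0$, that
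\begin{equation}\label{failure}
\EE_{t\in[N]}\sum_{(\rho,U)\in\cH}\phi_\rho\big|_{t_i=t_0+Qt+z(U)\cdot\mathbf c}<1-\epsilon
\end{equation}
has $K_{>i}$-weighted probability $o(1)$. Suppose not. Applying \eqref{face} to a countable dense family of tests, we find a sequence of parameters and samples for which \eqref{failure} holds, $N\to\infty$ and every $\Delta$ tends to zero. We may assume that the Lipschitz functions defining the models on the relevant cells converge uniformly.

Apply Theorem \ref{irrational} to the orbits $p$. The limiting distribution of $p(t)$ is an average of Haar measures on the closed orbits $\varepsilon(x_0)H\gamma(t_1)\Gamma$, with $x_0\in(0,1)$ and $t_1$ a residue modulo the period. Fix one of them. After conjugating $H$ by $\varepsilon(x_0)$, write it as $Y=Hx$. In Step 3, take $t\equiv t_1$ and $u\equiv0$ modulo the period, and let the box shrink to $(x_0,0)$. We find that the projection to $X_\alpha^{\{0,1\}^n}$ of the Haar measure on $\HK^n(H)(x,\dots,x)$ is invariant under the face map. So Lemma \ref{lifting} applies.

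Let $\ZZ^{\mathcal S}\times\mathcal T$ act on $\ZZ^{\mathcal S}\times H$, and put $S_\alpha=(\mathbf e_\alpha,\widetilde T_\alpha)$ for $\alpha\in\mathcal S$. For $z\in\mathcal Z$ and $\eta\in H$, evaluate the limiting functions representing the $g_{F,C}$ at position $0$ of the $(\alpha,z)$-coordinate of $\eta x$. Let $\chi_\alpha(z,\eta)$ be the set of $C$ for which the value exceeds $2\tau$. The remaining colours are arbitrary, and the remaining symbols act trivially.

For each $\eta\in H$, Lemma \ref{Ramsey} with $\xi=(0,\eta)$ gives a pair $(\rho,U)$. Write $U\xi=(z(U),\eta')$. By \eqref{correction}, the two sides of \eqref{return} record the model values of $(G+V)\circ\rho$ and of $G\circ\rho$ at the point $\eta'x$, with $t_i$ translated by $z(U)\cdot\mathbf c$. Consecutive steps read their common value from different coordinates of $X$. The two readings agree along $p$, and hence on $Y$. So $\eta'x$ lies in the closed set $Y_{\rho,U}\subset Y$ on which these translated model values satisfy $\mathcal A(\cF\circ\rho)$.

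The group $\mathcal T$ is amenable, so it preserves a mean on $H$. Since $\mathcal T$ contains the left translations, this mean induces the Haar measure $m_Y$ on continuous functions on $Y$. In particular, it gives the preimage of a closed set at most the Haar measure of that set. We have shown that $H$ is covered by one $\mathcal T$-translate of the preimage of each $Y_{\rho,U}$. Therefore $\sum_{(\rho,U)}m_Y(Y_{\rho,U})\geq1$. Averaging over $Y$ contradicts \eqref{failure}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{aligned}]
Let $\cF_i$ consist of the forms in $\cF$ with pivot $i$, so that $\cF_m$ is empty. Put $\mathcal R_1=\{\mathbf 1\}$. Given $\mathcal R_i$, let $\cH_i$ be the set provided by Lemma \ref{Ramsey} for $\cF_i\circ\mathcal R_i$, and put
\[
\mathcal R_{i+1}=\{\rho'\rho:\ \rho'\in\mathcal R_i,\ (\rho,U)\in\cH_i\},\qquad E_i=\mathcal A\bigl((\cF_i\cup\dots\cup\cF_m)\circ\mathcal R_i\bigr).
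\]
By Lemma \ref{one pivot}, some $(\rho,U)\in\cH_i$ satisfies
\[
\mu\bigl(E_{i+1}\cap\mathcal A(\cF_i\circ\mathcal R_i\rho)\bigr)\geq\mu(E_{i+1})/|\cH_i| .
\]
The event on the left is contained in the rescaling of $E_i$ by $\rho$. Since $\mu$ is invariant, $\mu(E_i)\geq\mu(E_{i+1})/|\cH_i|$. As $\mu(E_m)=1$ and $E_1=\mathcal A(\cF)$, we may take $\delta=\prod_{i<m}|\cH_i|^{-1}$.
\end{proof}

\section{Proofs of Theorems \ref{main general} and \ref{leading}}

\begin{proof}[Proof of Theorem \ref{leading}]
Take the integers $s_F$ from Proposition \ref{counting} and let $s=\max_Fs_F$. Take $\delta$ from Proposition \ref{aligned} and put $\epsilon=\delta/(4r|\cF|)$. Choose the weights $\nu_I$ and a common $\tau$ by Lemma \ref{calibration}. Choose approximants $g_{F,C,n}$ as in Proposition \ref{counting}, and construct $\mu$ from these weights and functions.

Write $\gamma_{F,C}=\gamma^{s_F}_{\nu_{I(F)},C}$, and fix $g_{F,C}=g_{F,C,n}$ with $\norm{g_{F,C}-\gamma_{F,C}}_1\leq\epsilon\tau$. By \eqref{isometry},
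\begin{equation}\label{error one}
\mu\bigl(|g_{F,C}(F)-G_{F,C}|>\tau\bigr)\leq\epsilon .
\end{equation}

Let $\psi:[0,1]\to[0,1]$ be Lipschitz, equal to $1$ on $[0,2\tau]$ and to $0$ from $3\tau$ onwards. By Lemma \ref{removal}, all weights may be dropped from the average of a function of the single monomial $F^\flat$. By \eqref{product law} and Lemma \ref{calibration},
\begin{equation}\label{error two}
\mu\bigl(c(F^\flat)=C,\ g_{F,C}(F^\flat)\leq2\tau\bigr)\leq\sup_\theta\int\gamma^{s_F}_{\nu_\theta,C}\,\psi(g_{F,C})\leq2\epsilon .
\end{equation}
For the last inequality, note that $\psi(g_{F,C})>0$ forces $\gamma_{F,C}<4\tau$ or $|g_{F,C}-\gamma_{F,C}|>\tau$.

Remove the events in \eqref{error one} and \eqref{error two} from $\mathcal A(\cF)$, for all $F$ and $C$. What remains has measure at least $\delta-3r|\cF|\epsilon=\delta/4$. On this set, for each $F$ and for $C=c(F^\flat)$, we have in turn $g_{F,C}(F^\flat)>2\tau$, $g_{F,C}(F)\geq2\tau$ and $G_{F,C}\geq\tau$. Proposition \ref{counting} gives
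\[
\mu\bigl(c(F)=c(F^\flat)\text{ for all }F\in\cF\bigr)\geq\tfrac14\delta\tau^{|\cF|}>0 .
\]
This event is open and closed, so it has positive measure under some $\mu_\cG$. It therefore occurs for actual tuples $y$, with $j_1>\dots>j_m\geq3$ and the $e_i$ fixed and $w$ arbitrarily large. The size conditions follow from $Z_{j_i}\leq y_i\leq Z_{j_i}^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main general}]
By the finite unions theorem \cite{H} and compactness, there is $m$ such that every $r$-colouring of the non-empty subsets of $[m]$ admits $B_1<\dots<B_k$ whose non-empty unions all have one colour. For any $B_1<\dots<B_k$ and $F\in\cF$, the polynomial $F(y_{B_1},\dots,y_{B_k})$ is a monic admissible form. Apply Theorem \ref{leading}, with $mR$ in place of $R$, to all the proper forms that arise in this way.

For the resulting $y$, colour $B\subset[m]$ by $c(y_B)$, choose $B_1<\dots<B_k$ as above and put $x_i=y_{B_i}$. All the products $x_I$ have one colour, and each $F(x)$ has the colour of its leading term, which is one of these products.
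\end{proof}

\section{Sharpness and a further question}

\begin{proof}[Proof of Proposition \ref{sharp}]
Colour $n$ by its last non-zero digit in base $5$ and by the quarter of $\RR/\ZZ$ that contains $\log_{10}n$. Suppose that the family is monochromatic at $x$. It contains $x_1$, $x_2$ and $x_1x_2$, so the common digit is $1$.

Let $A$, $B$ and $A+2B$ have the common colour. The digit of $A+2B$ would be $3$ if $v_5(A)=v_5(B)$, and $2$ if $v_5(A)>v_5(B)$. Hence $v_5(A)<v_5(B)$. If $B\geq A$, then $(A+2B)/B\in(2,3]$, which puts $B$ and $A+2B$ in different quarters. Hence $A>B$.

Apply this to the admissible forms $x_1\cdots x_{i-1}+2x_i$ and $x_i+2x_{i+1}\cdots x_k$. We obtain
\[
v_5(x_i)>v_5(x_1\cdots x_{i-1})\quad(i>1),\qquad x_i>x_{i+1}\cdots x_k\quad(i<k).
\]
Applying it to $x_I+2x_J$ gives $v_5(x_I)<v_5(x_J)$ and $x_I>x_J$. These force $\max I<\max J$ and $\min I<\min J$, a contradiction.
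\end{proof}

Proposition \ref{sharp} uses the coefficient $2$, so it does not exclude the single expression $x_1x_3+x_2$. Our method does not reach that expression, nor bracketed ones such as $x_1(x_2+x_3)$. We leave the following question open.

\begin{question}
Does every finite colouring of $\NN$ admit $x_1,\dots,x_k$ such that all expressions formed with $+$, $\times$ and brackets, using each variable at most once, have one colour?
\end{question}

\end{document}
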